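\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\st}{\mathrm{st}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title{The Isotopy Classification of Two-Sheeted Legendrian Weaves\\
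{\footnotesize -- Belts, Half-Turns and Cross-Ratios --}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to Legendrian isotopy in the standard contact five-sphere, the Legendrian surfaces defined by bridgeless cubic planar graphs. First, we show that rotating by $\pi$ the part of a graph inside a four-edge cut does not change the isotopy class of its surface. Second, we prove that this move and the rearrangement of connected summands account for all coincidences. The proof reconstructs the graph from the flag moduli space of the surface and its microlocal monodromies, which therefore form a complete invariant of this family. In particular, a cyclically five-edge-connected graph is determined by its Legendrian surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

A cubic graph on the sphere can be read as the crossing locus of a wavefront with two sheets. The sheaves on this wavefront are the colorings of the faces of the graph by points of a projective line, and their monodromies are cross-ratios. This article runs the construction backwards. We start from the field generated by the cross-ratios, find the edges of the graph among its valuations, and determine exactly how much of the graph is lost on the way.

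\section{Introduction}

Few families of Legendrian surfaces have been classified up to isotopy. Loose Legendrians obey an $h$-principle \cite{Mur}, and the conormal torus of a knot remembers the knot \cite{ENS,She}. A third family was introduced by D.~Treumann and E.~Zaslow \cite{TZ}: a cubic planar graph, or dually a triangulation $T$ of $\S^2$, defines a Legendrian surface $\La(T)\subset(\S^5,\xi_\st)$. These are the Legendrian weaves with two sheets, in the terminology of R.~Casals and E.~Zaslow \cite{CZ}.

The chromatic polynomial of $T$ is an isotopy invariant of $\La(T)$ \cite{TZ}. It also appears in the contact dg-algebra \cite{CM}, and related invariants are studied in \cite{Sac,SSZ,RS}. In the other direction, it is shown in \cite[Theorem 4.10]{CZ} that gluing two triangulations along a face produces a Legendrian connected sum. See \cite{DR,HR} for sums of tori. These results give necessary conditions and one sufficient condition for two surfaces to be isotopic. To our knowledge, the classification problem has remained open: \emph{for which $T$ and $T'$ are $\La(T)$ and $\La(T')$ Legendrian isotopic?} We solve it here.

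\subsection{Summary of Contributions}
We rely on the central idea of \cite{CZ}: a weave is a planar diagram, isotopies are moves on the diagram, and its sheaf invariant is an incidence problem for flags. We add the following.

\begin{itemize}
\item[A.] {\bf A New Move.} A half-turn of the disk bounded by a 4-cycle of $T$ is realized by a Legendrian isotopy. This is proven in Section \ref{sec:isotopies}.
\item[B.] {\bf Edges as Valuations.} An isotopy carries the divisor on which two adjacent flags collide to a boundary divisor of $\overline{M}_{0,n}$. If the image is not again given by an edge, then a whole 4-cycle of edges fails in the same way. This is the content of Section \ref{sec:field} and Proposition \ref{prop:bad}.
\item[C.] {\bf Reconstruction.} Such 4-cycles can be eliminated by half-turns, starting from an innermost one. This is carried out in Section \ref{sec:reconstruction}.
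\end{itemize}

\subsection{Main Results}
A \emph{triangulation} is a triangulation of the oriented sphere without loops, with multiple edges allowed, up to orientation-preserving isomorphism. These are the duals of the connected bridgeless cubic graphs on $\S^2$. The orientation of $\S^2$ orients $\La(T)$, and $\overline T$ denotes the mirror image of $T$.

If a 3-cycle of $T$ does not bound a face, we cut along it and cap each side with a face. We then write $T=T_1\#T_2$. A triangulation with at least four vertices is \emph{prime} if every 3-cycle bounds a face. Repeated cutting decomposes $T$ into \emph{prime factors}.

\begin{definition}
A \emph{belt} in a triangulation without multiple edges is a 4-cycle $(a,b,c,d)$ with no chord. The \emph{half-turn} along a belt removes one of the two disks that it bounds and glues it back by the rotation $a\leftrightarrow c$, $b\leftrightarrow d$.\hfill$\Box$
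\end{definition}

Let $X(T)\subset\Hom(H_1(\La(T);\Z),\C^*)$ be the closure of the image of the flag moduli space under microlocal monodromy, as recalled in Subsection \ref{ssec:flag}.

\begin{thm}[Classification]\label{thm:main}
Let $T,T'$ be triangulations, decomposed into prime factors $H_1,\ldots,H_k$ and $H'_1,\ldots,H'_l$. The following are equivalent.
\begin{itemize}
\item[(i)] $\La(T)$ and $\La(T')$ are isotopic as oriented Legendrian surfaces in $(\S^5,\xi_\st)$.
\item[(ii)] Some isomorphism $H_1(\La(T);\Z)\cong H_1(\La(T');\Z)$ preserves the intersection forms and identifies $X(T)$ with a translate of $X(T')$.
\item[(iii)] $k=l$ and, after reordering, each $H'_i$ is obtained from $H_i$ by a sequence of half-turns.
\end{itemize}
The surfaces are isotopic without regard to orientation if and only if (iii) holds for $T'$ or for $\overline{T'}$.
\end{thm}

Condition (iii) is a finite check, so isotopy within this family is decidable. When there are no belts, nothing is lost.

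\begin{cor}[Rigidity]\label{cor:rigid}
Let $T$ be prime and without belts, and let $T'$ be any triangulation. Then $\La(T)$ and $\La(T')$ are isotopic as oriented Legendrians if and only if $T\cong T'$.\hfill$\Box$
\end{cor}

This applies to the dual of every cyclically 5-edge-connected cubic planar graph, and thus to every fullerene \cite{Dos}. Section \ref{sec:proof} gives non-isomorphic prime triangulations with isotopic surfaces, and non-isotopic surfaces with isomorphic flag moduli spaces.

\begin{remark}
A graph with a bridge gives a loose Legendrian \cite[Section 4.10]{CZ}, which is governed by \cite{Mur}; this is why loops are excluded. We make no claim about weaves with three or more sheets.\hfill$\Box$
\end{remark}

\begin{remark}
Theorem \ref{thm:main} has the same shape as Whitney's 2-isomorphism theorem \cite{Whi} and Greene's theorem on alternating mutants \cite{Gre}. The half-turn is an analogue of Conway mutation, and the involution that implements it on flags is the classical symmetry of four points on a line, cf.~\cite{Rub}. It is different from the Legendrian mutation of \cite{CZ}. Reading boundary divisors from the group of units is the method of geometric tropicalization \cite{HKT}.\hfill$\Box$
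\end{remark}

{\bf Basic Notation.} The vertex set of $T$ is $V$, and $n=|V|$. We call $T$ \emph{simple} if it has no multiple edges. The \emph{apexes} of an edge are the third vertices of its two faces. Faces are listed counterclockwise. For a belt $C$ with a chosen side, $I$ and $O$ are the sets of vertices strictly inside and strictly outside. An edge is \emph{inner} if it has an endpoint in $I$, and \emph{outer} if it has an endpoint in $O$.

\section{Triangulations and Legendrian Weaves}\label{sec:weaves}

In this section we recall the surfaces $\La(T)$ and their flag moduli, and list the prime triangulations.

\subsection{Weaves}
Let $G$ be the cubic graph dual to $T$. The weave $\La(T)\subset J^1\S^2$ has a front with two sheets, which cross over the edges of $G$ \cite[Section 2.3]{CZ}. Near each vertex of $G$ it is modeled on the smooth Legendrian plane $\La_0\subset J^1\R^2$ with $D_4^-$ front $w\mapsto(w^2,\tfrac23\mathrm{Re}\,w^3)$, $w\in\C$. We place $\La(T)$ in $\S^5\subset\C^3$ by identifying a neighborhood of the zero section with a neighborhood of the real sphere $\S^2\subset\S^5$.

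The projection $\La(T)\to\S^2$ is a double cover branched at the $2n-4$ vertices of $G$, so $\La(T)$ has genus $n-3$. A reflection of $\R^3$ belongs to the connected group $U(3)$. Hence $\La(\overline T)$ is isotopic to $\La(T)$ with the reversed orientation.

For edges $e,f$ of $T$, let $\varepsilon(e,f)$ be the number of faces in which $f$ follows $e$, minus the number in which $e$ follows $f$. The edge of $G$ dual to $e$ lifts to an oriented cycle $\gamma_e\subset\La(T)$, and $\langle\gamma_e,\gamma_f\rangle=\varepsilon(e,f)$, up to a universal sign that we fix \cite[Section 4]{TZ}. As for any hyperelliptic surface, the lifts of the edges of a spanning tree of $G$ generate $H_1(\La(T);\Z)$.

\subsection{Flag Moduli}\label{ssec:flag}
Attach a variable $z_v\in\P^1$ to each vertex of $T$. For an edge $e=uv$ with faces $(u,v,a)$ and $(v,u,c)$, define $x_e$ by the first of the following formulas; the second is a consequence.
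\begin{equation}\label{eq:cross}
x_e=\frac{(z_v-z_a)(z_u-z_c)}{(z_u-z_a)(z_v-z_c)},\qquad
1-x_e=\frac{(z_u-z_v)(z_a-z_c)}{(z_u-z_a)(z_v-z_c)}.
\end{equation}
The following is all that we use from sheaf theory.

\begin{thm}[{\cite[Section 4]{TZ}, \cite[Theorem 5.3 and Section 7.2]{CZ}, \cite{GKS,Gui}}]\label{thm:sheaves}
The complex moduli space of microlocal rank-one sheaves on $\La(T)$ is
$$\mathcal M(T)=\{(z_v)\in(\P^1)^V: z_u\ne z_v\text{ for every edge }uv\}/\PGL_2 .$$
The microlocal monodromy along $\gamma_e$ is $\pm x_e$. A Legendrian isotopy in $(\S^5,\xi_\st)$ induces an isomorphism of these moduli spaces which preserves microlocal monodromy, up to a fixed local system of signs.\hfill$\Box$
\end{thm}

Thus $X(T)$ is an irreducible variety, well defined up to translation, and (i) implies (ii) in Theorem \ref{thm:main}.

\subsection{Prime Triangulations}\label{ssec:prime}
Suppose that a prime $T$ has two edges $e_1,e_2$ joining $u$ and $v$. On either side of this 2-cycle, let $w$ be the apex of $e_1$. The 3-cycle formed by $e_2$ and the other two edges of that face must bound a face, so $w$ is the only vertex on that side. Hence $T$ is a specific triangulation $T_\st$ with four vertices, two of which have degree two.

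A simple prime is either the tetrahedron or has no vertex of degree three. In the second case we call it \emph{large}. A large prime has $n\geq6$, with equality only for the octahedron, and the two apexes of an edge are never adjacent. A half-turn of a large prime is again a large prime, since every 3-cycle lies on one side of the belt.

\section{Two Legendrian Isotopies}\label{sec:isotopies}

In this section we prove that (iii) implies (i). Both arguments shrink a piece of the weave and then move it rigidly. We use coordinates $(\xi,\eta,\tau)$ on $J^1\R^2$, with contact form $d\tau-\eta\cdot d\xi$.

\begin{prop}[Half-Turn]\label{prop:halfturn}
If $T^\mu$ is a half-turn of $T$, then $\La(T^\mu)$ and $\La(T)$ are isotopic as oriented Legendrians.
\end{prop}

\begin{proof}
The belt is a circle that meets $G$ in four points. Let $\Pi_\pm$ be the Legendrian planes with fronts $\tau=\pm\frac12(\xi_1^2-\xi_2^2)$, and let $\Pi=\Pi_+\cup\Pi_-$. The two fronts cross along four rays. The part of the weave inside the belt therefore extends to a weave $Y\subset J^1\R^2$ that agrees with $\Pi$ outside a compact set. The contact dilation $(\xi,\eta,\tau)\mapsto(s\xi,s\eta,s^2\tau)$ preserves $\Pi$; let $Y_s$ be the image of $Y$. For small $s$, we may choose $\La(T)$ to coincide with $Y_s$ over the unit disk.

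In the coordinate $\tau'=\tau-\frac12\xi\cdot\eta$, the contact form is $d\tau'+\frac12(\xi\cdot d\eta-\eta\cdot d\xi)$. It is invariant under $\mathrm{Sp}(4,\R)$ acting on $(\xi,\eta)$, and $\Pi_\pm$ are transverse Lagrangian planes in $\{\tau'=0\}$. Let $A_t\in\mathrm{Sp}(4,\R)$, $t\in[0,1]$, act on $\Pi_+$ by the rotation through $\pi t$, and on $\Pi_-$ by the inverse transpose with respect to the symplectic pairing. Then $A_t(\Pi)=\Pi$, $A_0=\mathrm{Id}$ and $A_1=-\mathrm{Id}$.

If $s$ is small, every $A_t(Y_s)$ agrees with $\Pi$ outside a fixed small ball. Replacing $Y_s$ by $A_t(Y_s)$ in this ball defines a Legendrian isotopy of $\La(T)$. Finally, $A_1$ is the lift of the rotation $\xi\mapsto-\xi$ of the base, so the isotopy ends at $\La(T^\mu)$.
\end{proof}

The next statement is the oriented form of \cite[Theorem 4.10(3)]{CZ}. We include the argument because orientations matter in Theorem \ref{thm:main}.

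\begin{prop}[Connected Sum]\label{prop:sum}
The oriented isotopy class of $\La(T_1\#T_2)$ depends only on those of $\La(T_1)$ and $\La(T_2)$.
\end{prop}

\begin{proof}
Remove the gluing face from $T_2$. The weave over the remaining disk extends to a Legendrian $Y\subset J^1\R^2$ that agrees with $\La_0$ outside a compact set. The contact dilations $(\xi,\eta,\tau)\mapsto(s^2\xi,s\eta,s^3\tau)$ preserve $\La_0$ and shrink this compact set to the origin. Thus $\La(T_1\#T_2)$ is obtained by inserting a small copy of $Y$ through a germ of contact embedding
$$(J^1\R^2,\La_0,0)\longrightarrow(\S^5,\La(T_1),\mathrm{pt}),$$
which preserves the coorientation and the orientation of the Legendrian.

Any two such germs are joined by a path. Indeed, $\La(T_1)$ is connected, so we may assume that they have the same center. In Darboux charts where the Legendrian is flat, rescaling then deforms their difference to a linear conformally symplectic map that preserves an oriented Lagrangian plane, and such maps form a connected group. A small enough copy of $Y$ can be inserted along the whole path. It can likewise be carried along an ambient isotopy of $\La(T_1)$. So the result depends on $T_1$, and on its gluing face, only through the oriented class of $\La(T_1)$. The same holds for $T_2$, by symmetry.
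\end{proof}

The operation $\#$ on oriented isotopy classes of weaves is therefore well defined. It is commutative and associative, as one sees by choosing the gluing faces suitably. Together with Proposition \ref{prop:halfturn}, this proves that (iii) implies (i).

\section{The Cross-Ratio Field}\label{sec:field}

In this section $T$ is simple. We translate condition (ii) into field theory and study the boundary divisors of $\mathcal M(T)$.

\subsection{Monomials}
Let $K(T)=\C(M_{0,V})$ be the field of $\PGL_2$-invariant rational functions of the $z_v$. It has transcendence degree $n-3$. For $e=uv$ write $p_e=z_u-z_v$, with either sign. Let $U(T)\subset K(T)^*$ be the group of monomials
$$x=\lambda\prod_e p_e^{a_e(x)},\qquad \lambda\in\C^*,\qquad \sum_{e\ni v}a_e(x)=0\ \text{ for all }v\in V,$$
and set $L(T)=U(T)/\C^*$. We use the same letter for a monomial and its class. By \eqref{eq:cross} we have $x_e\in U(T)$ and $a_f(x_e)=\varepsilon(e,f)$.

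\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(a)] The assignment $\gamma_e\mapsto x_e$ defines an isomorphism $H_1(\La(T);\Z)\cong L(T)$. The intersection form satisfies $\langle x,x_e\rangle=a_e(x)$.
\item[(b)] The linear relations among the $x_e$ in $L(T)_\Q$ are those with coefficients $d_u+d_v$ on the edges $uv$, for a function $d:V\to\Q$.
\item[(c)] The $x_e$ generate $K(T)$. Likewise, the $x_e$ of the interior edges of a triangulated disk in $T$ generate the field of invariant functions of its vertices.
\end{itemize}
\end{lemma}

\begin{proof}
The $\gamma_f$ generate $H_1$ and the form is unimodular. So $\gamma\mapsto(\langle\gamma,\gamma_f\rangle)_f$ is injective with saturated image, and it sends $\gamma_e$ to the exponent vector of $x_e$. The $n$ vertex conditions are independent because $T$ is connected and contains a triangle. Hence $L(T)$ has rank $(3n-6)-n=2n-6$, which proves (a). By (a), a vector of coefficients is a relation exactly when it is orthogonal to all exponent vectors, which gives (b). For (c), normalize one face to $0,1,\infty$ and solve for the other vertices one face at a time.
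\end{proof}

\begin{definition}
An \emph{equivalence} $h:T\to T'$ is a $\C$-linear field isomorphism $K(T)\to K(T')$ that maps $U(T)$ onto $U(T')$ and preserves the intersection form.\hfill$\Box$
\end{definition}

By Lemma \ref{lem:lattice}, condition (ii) for simple $T,T'$ yields an equivalence.

\begin{lemma}\label{lem:fulldegree}
A subgroup of corank at most one in $L(T)$ generates a field of transcendence degree $n-3$.
\end{lemma}

\begin{proof}
Otherwise a non-zero derivation $\theta$ of $K(T)$ kills the subgroup. Since $U(T)$ generates $K(T)$, we can rescale $\theta$ so that $\theta(x)/x=\rho(x)$ for a non-zero homomorphism $\rho:L(T)\to\Q$. Extend $\theta$ to $\C(z_v:v\in V)$.

The three $p_e$ of a face satisfy a linear relation, so $\dlog(p_{e_1}/p_{e_3})\wedge\dlog(p_{e_2}/p_{e_3})=0$. Summing over the faces gives
$$\sum_{e,f}\varepsilon(e,f)\,\dlog p_e\wedge\dlog p_f=0 .$$
This is the Lagrangian property of $X(T)$, see \cite{TZ,DGG}. Contracting with $\theta$ gives $\sum_e\rho(x_e)\dlog p_e=0$. The forms $\dlog p_e$ are linearly independent over $\C$, so $\rho=0$, a contradiction.
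\end{proof}

\subsection{Sums and Half-Turns}\label{ssec:sums}
Let $T=T_1\#T_2$, and normalize the common triangle to $0,1,\infty$. Then $K(T_1)$ and $K(T_2)$ are algebraically independent subfields that generate $K(T)$. For an edge $e$ of the common triangle, \eqref{eq:cross} gives $x_e=x_e^{T_1}x_e^{T_2}$. The other edges keep their cross-ratios, and by Lemma \ref{lem:lattice}(b) those of $T_i$ span $L(T_i)_\Q$. Hence $L(T)=L(T_1)\oplus L(T_2)$, an orthogonal sum compatible with the forms.

The non-facial triangles of a simple triangulation do not cross. So its prime factors are the nodes of a tree whose edges are these triangles. Iterating the above,
\begin{equation}\label{eq:product}
L(T)=\bigoplus_H L(H),\qquad x_e=\prod_{H\ni e}x_e^H,
\end{equation}
where $H$ runs over the prime factors.

We shall twice use the following remark. If a linear map between spaces with skew forms preserves $\langle x,y\rangle$ whenever $y$ lies in a fixed hyperplane, then it preserves the form.

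\begin{lemma}\label{lem:algturn}
Let $T^\mu$ be the half-turn of $T$ along a belt $C$. There is an equivalence $m:T^\mu\to T$ with $m(x_e)=x_e$ for every edge $e$ not on $C$.
\end{lemma}

\begin{proof}
Write $C=(a,b,c,d)$, counterclockwise around $I$. Let $J$ be the M\"obius involution with $z_a\leftrightarrow z_c$ and $z_b\leftrightarrow z_d$. Let $m$ substitute $J(z_v)$ for $z_v$, for all $v\in I$. It fixes the cross-ratios of the outer edges. It also matches those of the inner edges, by M\"obius invariance.

Let $(b,a,q)$ and $(c,d,r)$ be faces of $T$, so that $(a,b,r)$ is a face of $T^\mu$. Taking $z_a=0$ and $z_c=\infty$, so that $J(z)=z_bz_d/z$, one computes
$$m(x_{ab})=\frac{(z_d-z_r)(z_a-z_q)(z_b-z_c)}{(z_r-z_c)(z_b-z_q)(z_d-z_a)}.$$
This lies in $U(T)$, and its exponents on the edges off $C$ are those of $x_{ab}$ in $T^\mu$. The same holds for the other edges of $C$. As $m$ is an involution, it maps $U(T^\mu)$ onto $U(T)$. It preserves all pairings with the $3n-10$ edges off $C$. By Lemma \ref{lem:lattice}(b), these edges satisfy $n-3$ independent relations, so they span a hyperplane. Hence $m$ preserves the form.
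\end{proof}

\subsection{Boundary Divisors}\label{ssec:boundary}
The boundary of $\overline M_{0,V}$ is a normal crossing divisor. Its components
$$D_S\cong\overline M_{0,S\cup *}\times\overline M_{0,S^c\cup *}$$
are indexed by the partitions $V=S\sqcup S^c$ with $|S|,|S^c|\geq2$ \cite{Knu}. Let $\nu_S$ be the valuation of $D_S$. Its residue field is generated by two algebraically independent fields $K_S$ and $K_{S^c}$, of transcendence degrees $|S|-2$ and $|S^c|-2$. Substituting $z_v=z_*+tw_v$ for $v\in S$ gives the following facts.

\begin{itemize}
\item[(B1)] For $x\in U(T)$ we have $\nu_S(x)=\sum_{e\subset S}a_e(x)=\sum_{e\subset S^c}a_e(x)$. If this vanishes, then $x$ reduces to a constant times
$$\prod_{e\subset S}p_e^{a_e(x)}\cdot\prod_{e\subset S^c}p_e^{a_e(x)}\in K_S^*\cdot K_{S^c}^*,$$
where the node is placed at $\infty$ on both components.
\item[(B2)] A cross-ratio reduces to $0$, $1$ or $\infty$ if $S$ contains exactly two of its four points. Otherwise it reduces to a non-constant element of $K_S$ or of $K_{S^c}$.
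\end{itemize}

In particular, an edge $e$ defines a valuation $\nu_e$, and $\nu_e(x)=\langle x,x_e\rangle$.

\begin{lemma}\label{lem:contract}
Let $e$ be an edge of a simple prime $H$, and let $H/e$ be the simple triangulation obtained by contracting it. Reduction at $\nu_e$ maps $\{x\in U(H):\nu_e(x)=0\}$ onto $U(H/e)$, and it sends $x_e$ to $1$. In $L(H)_\Q$, the classes with constant reduction are the multiples of $x_e$.
\end{lemma}

\begin{proof}
The edge $e=uv$ lies in only two 3-cycles, so $H/e$ is simple. Reduction sets $z_u=z_v$. Lift an exponent vector of $H/e$ arbitrarily to the edges of $H$ other than $e$. Its sums at $u$ and $v$ are opposite, and we correct both by changing the exponents of $ua$ and $va$ by opposite amounts, where $a$ is an apex of $e$. This proves surjectivity. The kernel has rank $(2n-7)-(2n-8)=1$, and $x_e$ reduces to $1$ by \eqref{eq:cross}.
\end{proof}

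\begin{lemma}[Recognition]\label{lem:recognition}
Let $n\geq5$, and let $\nu:K(T)^*\to\Z$ be a surjective valuation, trivial on $\C^*$ and non-zero on $U(T)$. Let $L_\nu\subset L(T)$ be its kernel. Suppose that the reductions of every subgroup of corank at most one in $L_\nu$ generate a field of transcendence degree $n-4$. Then $\nu=\nu_S$ for some $S$.
\end{lemma}

\begin{proof}
Let $W\subset\overline M_{0,V}$ be the center of $\nu$, and let $D_{S_1},\ldots,D_{S_k}$ be the boundary divisors that contain $W$. Then $\dim W\leq n-3-k$. Let $L_0$ be the common kernel of the $\nu_{S_i}$ on $L(T)$. Its elements are units in the local ring of $W$. Thus $L_0\subset L_\nu$, which forces $k\geq1$, and the reductions of $L_0$ lie in $\C(W)$.

The corank of $L_0$ in $L_\nu$ is at most $k-1$. If $k\geq2$, adjoining at most $k-2$ elements to $L_0$ gives a subgroup of corank at most one in $L_\nu$. Its reductions have transcendence degree at most $(n-3-k)+(k-2)=n-5$, against the hypothesis. So $k=1$, and $L_0$ has finite index in $L_\nu$. The hypothesis now gives $\dim W=n-4$. Hence $W=D_{S_1}$ and $\nu=\nu_{S_1}$.
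\end{proof}

\subsection{Splittings}
A \emph{splitting} of $T$ is a decomposition $L(T)_\Q=A_1\oplus A_2$ such that the monomials with classes in $A_1$ and those with classes in $A_2$ generate algebraically independent fields.

\begin{lemma}\label{lem:splitting}
For every splitting of $T$ and every prime factor $H$, the space $L(H)_\Q$ is contained in $A_1$ or in $A_2$.
\end{lemma}

\begin{proof}
Write $K=K(T)$ and $L=L(T)$. Let $N$ be the kernel of the $K$-linear map $\dlog:L\otimes K\to\Omega_{K/\C}$, and let $\pi$ be the projection onto $A_1$ along $A_2$. The images of $A_1\otimes K$ and $A_2\otimes K$ meet only in zero, so $\pi(N)\subset N$.

Let $e$ be an edge of $H$. Extend $\nu_e$ from $K(H)$ to $K$ by the Gauss valuation, trivial on the other prime factors. Let $R$ be its valuation ring and $\kappa$ its residue field. Some monomial has non-zero valuation, and the reductions of monomials generate $\kappa$ by Lemma \ref{lem:contract}. So $\dlog$ maps $L\otimes R$ onto the free module $\Omega_R(\log)$ of logarithmic differentials. Its kernel $N\cap(L\otimes R)$ is therefore a direct summand, and it is preserved by $\pi$. Hence $\pi$ preserves the kernel of $L\otimes\kappa\to\Omega_R(\log)\otimes\kappa$.

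A class $x\in L$ lies in this last kernel exactly when it has valuation zero and constant reduction. By Lemma \ref{lem:contract}, these classes span the line $\Q x_e^H$. Thus $x_e^H$ is an eigenvector of $\pi$, so it lies in $A_1$ or in $A_2$. Color the edges of $H$ accordingly.

At a vertex $v$ of $H$, the classes of the edges at $v$ sum to zero. Applying $\pi$, so do those of the first color. By Lemma \ref{lem:lattice}(b), this relation has coefficients $d_u+d_w$. They vanish on $H-v$, which is connected and contains a triangle, so $d$ vanishes away from $v$. Hence all edges at $v$ have the same color. As $H$ is connected, all of its edges do.
\end{proof}

\begin{cor}\label{cor:factors}
An equivalence $h:T\to T'$ induces a bijection between the prime factors, and restricts to an equivalence between corresponding factors.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:splitting} to the pullbacks of the splittings \eqref{eq:product} of $T'$. It shows that each $h^{-1}L(H')_\Q$ is a sum of spaces $L(H)_\Q$. The same holds with $T$ and $T'$ exchanged, so each sum has a single term. The lattices are direct summands, so they correspond as well.
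\end{proof}

\section{Reconstruction of a Prime Triangulation}\label{sec:reconstruction}

In this section $T$ and $T'$ are large primes and $h:T\to T'$ is an equivalence. They have the same number $n$ of vertices.

\subsection{Good and Bad Edges}
An edge $e$ of $T$ is \emph{good} if $h(x_e)\in\C^*x_{e'}$ for an edge $e'$ of $T'$, and we then call $e'$ good as well. All other edges are \emph{bad}. A belt is \emph{bad} if its four edges are bad. The exponents of $x_e$ determine the quadrilateral around $e$, and hence $e$. So $e\mapsto e'$ is a bijection between the good edges of $T$ and those of $T'$, and it preserves $\varepsilon$.

\begin{prop}\label{prop:bad}
If $f$ is good, then $h(x_f)=x_{f'}$. If $f$ is bad, then it lies on a bad belt.
\end{prop}

\begin{proof}
By Lemma \ref{lem:contract}, and Lemma \ref{lem:fulldegree} applied to $T/f$, the valuation $\nu_f\circ h^{-1}$ satisfies the hypothesis of Lemma \ref{lem:recognition}. So it equals $\nu_S$ for a set $S$ of vertices of $T'$. We identify the two residue fields through $h$. The reductions of monomials of $T'$ then form the group $U(T/f)$.

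Suppose that $h(x_f)=\lambda x_{f'}$. Since $x_f$ reduces to $1$, the cross-ratio $x_{f'}$ reduces to $\lambda^{-1}$. By (B2), $\lambda=1$.

Now let $f$ be bad. If $S$ or $S^c$ had two elements, they would form an edge $f'$, because $\nu_S$ is non-zero on $U(T')$. Then $\langle h(x),h(x_f)\rangle=\nu_f(x)=\langle h(x),x_{f'}\rangle$ for all $x$, and $f$ would be good. Hence $|S|,|S^c|\geq3$.

\emph{Step 1: $S$ defines a non-trivial splitting of $T/f$.}
The reductions have transcendence degree $n-4=(|S|-2)+(|S^c|-2)$. If the subgraph induced on $S$ were disconnected, the first factors in (B1) would be unchanged by translating one component. They would then have transcendence degree less than $|S|-2$, which is impossible. So $S$ is connected, and likewise $S^c$.

The edges between $S$ and $S^c$ are therefore dual to a single cycle, and they form a connected bipartite graph. On such a graph one can prescribe the vertex sums of an integer edge weighting, provided that the totals on the two sides agree. Given $x\in U(T')$ with $\nu_S(x)=0$, we can thus find a monomial with the same exponents as $x$ on the edges inside $S$, and with exponent zero on the edges inside $S^c$. The two totals are $-2\nu_S(x)=0$ and $0$.

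By (B1), it follows that $U(T/f)=B_1B_2$ with $B_1\subset K_S^*$ and $B_2\subset K_{S^c}^*$. Both groups contain non-constant elements, again by transcendence degree. By Lemma \ref{lem:splitting}, each prime factor of $T/f$ belongs to $B_1$ or to $B_2$, and both cases occur. Hence there is a non-facial triangle $\Delta$ of $T/f$ whose two adjacent prime factors belong to different groups.

\emph{Step 2: $\Delta$ comes from a bad belt.}
Write $f=ab$. Every 3-cycle of $T$ is a face, so $\Delta$ is not the image of a 3-cycle. It is therefore the image of a belt $C=(a,b,c,d)$. Let $g\neq f$ be an edge of $C$, with image $\bar g\subset\Delta$. As $C$ has no chord, $g$ shares no face with $f$, and $x_g$ reduces to the cross-ratio $x_{\bar g}$ of $T/f$.

By \eqref{eq:product}, $x_{\bar g}$ has a non-constant component in both $B_1$ and $B_2$. So it lies in neither $K_S$ nor $K_{S^c}$. By (B2), $h(x_g)$ is not a multiple of a cross-ratio. Thus $g$ is bad.
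\end{proof}

\subsection{Disks of Good Edges}
For a belt $C$ with a chosen side, let $K_\inn$ and $K_\out$ be the fields of invariant functions of the vertices in $I\cup C$ and in $O\cup C$. Together they generate $K(T)$.

\begin{lemma}\label{lem:disk}
\begin{itemize}
\item[(a)] If all edges are good, then $e\mapsto e'$ is induced by an orientation-preserving isomorphism $T\cong T'$.
\item[(b)] Suppose that all inner edges of a belt $C$ are good. Then $e\mapsto e'$ is induced on them by an orientation-preserving simplicial embedding $\varphi$ of the closed inner disk into $T'$. The cycle $\varphi(C)$ is a belt, and $h$ acts on $K_\inn$ by relabeling the variables through $\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be $T$ in case (a), and the closed inner disk in case (b). Every face of $D$ has at least two interior edges. In a large prime, three edges that pairwise share a face bound a face, because no vertex has degree three.

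Since $\varepsilon$ is preserved, the interior edges of each face of $D$ are sent to edges of a single face of $T'$, in the same cyclic order. Distinct faces have distinct images. Otherwise their interior edges would be three edges that pairwise share a face, and both faces would equal the face these edges bound. The maps on faces therefore glue to an orientation-preserving simplicial map $\varphi:D\to T'$, injective on faces.

The star of an interior vertex maps onto a full star, so no other vertex has the same image. This proves (a). In case (b), write $C=(a,b,c,d)$. The only possible identification is between opposite vertices of $C$, say $\varphi(a)=\varphi(c)$. As $T'$ is simple, the edges of $C$ would then be glued in pairs, and $\varphi$ would be onto. This is impossible, since $D$ has fewer faces than $T'$.

So $\varphi$ is an embedding. The cycle $\varphi(C)$ has vertices on both sides, so it has no chord. The last claim follows from Proposition \ref{prop:bad} and Lemma \ref{lem:lattice}(c).
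\end{proof}

A \emph{move} is a half-turn of $T$ or of $T'$ along a bad belt, together with the composition of $h$ with the equivalence of Lemma \ref{lem:algturn}. Good edges remain good under a move.

\begin{lemma}\label{lem:glue}
If all edges off a belt $C$ are good, then all edges are good after at most one move.
\end{lemma}

\begin{proof}
Lemma \ref{lem:disk} gives embeddings $\varphi_\inn$ and $\varphi_\out$ of the two disks. They have no face in common, since such a face would contain the images of two inner and two outer edges. By counting faces, the two images are complementary. So $\varphi_\inn$ and $\varphi_\out$ differ on $C$ by a rotation.

Both describe the action of $h$ on
$$\frac{(z_a-z_b)(z_c-z_d)}{(z_b-z_c)(z_d-z_a)}\in K_\inn\cap K_\out,$$
and a quarter turn inverts this function. So the rotation is by $0$ or by $\pi$. In the first case $h$ is the relabeling by an isomorphism $T\cong T'$, and all edges are good.

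In the second case $C$ is bad. Indeed, a good edge $g$ of $C$ would satisfy $\varphi_\inn(g)=g'=\varphi_\out(g)$, because $\varepsilon$ is preserved. After the half-turn along $C$, we are in the first case.
\end{proof}

\subsection{Removing a Disk}
Suppose that all inner edges of $C=(a,b,c,d)$ are good, and write $a'=\varphi(a)$, and so on. Let $T_1$ be obtained from $T$ by replacing the inner disk with the diagonal $ac$. Define $T_1'$ in the same way, using $a'c'$. Both are simple.

\begin{lemma}\label{lem:descent}
The map $h$ restricts to an equivalence $h_1:T_1\to T_1'$, and $h_1(x_{ac})=x_{a'c'}$. If an edge of $T_1$ other than $ac$ is good for $h$, then $h_1$ sends its cross-ratio to that of an edge of $T_1'$.
\end{lemma}

\begin{proof}
Let $U_0\subset U(T)$ consist of the monomials with exponent zero on all inner edges, and define $U_0'$ likewise. This is the orthogonal complement of the inner edges, so $h(U_0)=U_0'$. It is also the subgroup of $U(T_1)$ defined by $a_{ac}=0$.

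For an edge $g$ of $C$, let $y_g$ be its cross-ratio in $T_1$. By \eqref{eq:cross} we have $x_g=y_g\psi_g$ with $\psi_g\in K_\inn$, and $h(\psi_g)=\psi_{\varphi(g)}$ by Lemma \ref{lem:disk}. The classes $h(x_{ab})$ and $x_{a'b'}$ have the same pairings with all inner edges of $T'$. Hence, for some $u\in U_0'$,
$$h(x_{ab})=u\,x_{a'b'},\qquad h(y_{ab})=u\,y_{a'b'}.$$
The exponent of $ac$ in $y_{ab}$ is $\pm1$, so $U_0$ and $y_{ab}$ generate $U(T_1)$. Therefore $h(U(T_1))=U(T_1')$, and $h$ restricts to an isomorphism of the fields that these groups generate.

Define $j:L(T_1)\to L(T)$ as the identity on $U_0$, with $j(y_{ab})=x_{ab}$. It preserves the exponents of the outer edges, and thus the pairings with them. There are $3|O|+1$ outer edges, with $|O|$ independent relations by Lemma \ref{lem:lattice}(b). So they span a hyperplane of $L(T_1)_\Q$, which has dimension $2|O|+2$. Hence $j$ preserves the form, as does the analogous map $j'$. The displayed equations say that $hj=j'h_1$, so $h_1$ preserves the form.

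The equality $h_1(x_{ac})=x_{a'c'}$ holds because $x_{ac}\in K_\inn$. Finally, let $g$ be good for $h$, and consider its pairings with the inner edges. If $g$ is outer, they show that $g'$ is outer, and both cross-ratios are unchanged in $T_1$ and $T_1'$. If $g$ is on $C$, they show that $g'=\varphi(g)$, and then $h(y_g)=y_{g'}$.
\end{proof}

\subsection{The Induction}

\begin{thm}\label{thm:reconstruction}
Let $h:T\to T'$ be an equivalence of large primes. If $n=6$, assume that some edge is good. Then all edges become good after finitely many moves.
\end{thm}

\begin{proof}
We argue by induction on $n$. After some moves, we may assume that no sequence of moves increases the number of good edges. Suppose that a bad edge remains. By Proposition \ref{prop:bad} there is a bad belt. Choose a bad belt $C=(a,b,c,d)$ and a side of it with $|I|$ minimal.

We shall use the following observation. If $a,c$ have a common neighbor in $O$, and so do $b,d$, then $|O|=1$. Indeed, the two paths must cross, so the neighbors coincide. The four resulting 3-cycles are faces, and they fill the outer disk.

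\emph{Step 1: all inner edges are good.}
Suppose not. A bad inner edge lies on a bad belt $C_2$, which has a vertex $p\in I$. By minimality $C_2$ is not contained in the closed inner disk, so it has a vertex $q\in O$. The other two vertices of $C_2$ lie on $C$ and are not adjacent. So we may assume that $C_2=(a,p,c,q)$.

The 4-cycles $(a,p,c,b)$ and $(a,p,c,d)$ consist of bad edges. By minimality they are not belts. Hence $e=pb$ and $g=pd$ are edges, and $I=\{p\}$.

If $e$ or $g$ were bad, the same reasoning would give a bad belt $(b,p,d,q_2)$ with $q_2\in O$. By the observation, $T$ would be the octahedron with all three belts bad, against our assumption. So $e$ and $g$ are good. The six edges that share a face with $e$ or $g$ lie on $C$ or on $C_2$, and are bad. Consequently, every edge of $T'$ that shares a face with $e'$ or $g'$ is bad.

The edges $e$ and $g$ have the same apexes $a,c$. By \eqref{eq:cross}, $(1-x_e)/(1-x_g)\in U(T)$. Applying $h$ and Proposition \ref{prop:bad}, we get
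$$\frac{1-x_{e'}}{1-x_{g'}}\in U(T').$$
The apexes of an edge of $T'$ are not adjacent. So, by \eqref{eq:cross} and unique factorization, $e'$ and $g'$ have the same pair of apexes $\alpha,\beta$. Write $e'=u_1v_1$ and $g'=u_2v_2$, where $(u_1,v_1,\alpha)$ and $(u_2,v_2,\alpha)$ are faces.

If $v_1=u_2$ or $v_2=u_1$, then $e'$ and $g'$ are opposite edges at a vertex of degree four. Otherwise $v_1$ and $v_2$ are not consecutive around $\alpha$, so they are not adjacent. Then $(\alpha,v_1,\beta,v_2)$ is a bad belt that separates $u_1$ from $u_2$. The half-turn of the side containing $u_2$ is a move, and it makes $e'$ and $g'$ opposite edges at the vertex $v_1$, which now has degree four.

In either case, there is an orientation-preserving isomorphism from the star of $p$ to the star of that vertex, taking $e,g$ to $e',g'$. The field of the five points $p,a,b,c,d$ is generated by $x_e$ and $x_g$. So $h$ acts on it by this relabeling. This field contains $x_{pa}$, so the edge $pa$ is now good. This contradicts maximality.

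\emph{Step 2: the case $|O|=1$.}
Here $O$ is also a side of minimal size, so Step 1 applies to it. All edges off $C$ are good, and Lemma \ref{lem:glue} contradicts maximality.

\emph{Step 3: the case $|O|\geq2$.}
By the observation, we may assume that $a,c$ have no common neighbor in $O$. Then $T_1$ is a large prime with fewer than $n$ vertices. By Lemma \ref{lem:descent} and Corollary \ref{cor:factors}, $T_1'$ is also a large prime, and $h_1:T_1\to T_1'$ is an equivalence for which $ac$ is good. By induction, a sequence of moves makes all edges good for $h_1$.

These moves lift to $h$. Let $B$ be a bad belt of $T_1$; the case of $T_1'$ is symmetric. It does not contain the good edge $ac$. So the two faces at $ac$ lie on the same side of $B$, and $B$ is a belt of $T$. It is bad for $h$ by Lemma \ref{lem:descent}.

The half-turn of $T$ along $B$ is obtained from that of $T_1$ by putting the inner disk back in place of the diagonal. The boundary of this disk is again a belt, which we still call $C$, and its inner edges are still good. The substitution in Lemma \ref{lem:algturn} for $T$ restricts to the one for $T_1$. So the new $h_1$ is again the restriction of the new $h$, and we can continue.

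At the end, Lemma \ref{lem:disk}(a) gives an isomorphism $T_1\cong T_1'$ that matches the two diagonals. It therefore matches the outer edges, which are thus good for $h$. Now all edges off $C$ are good, and Lemma \ref{lem:glue} contradicts maximality once more.
\end{proof}

\section{The Classification and Examples}\label{sec:proof}

In this final section we remove the factors $T_\st$, complete the proof of the main theorem, and give two examples.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have shown that (iii) implies (i) and that (i) implies (ii). Assume (ii). By these two implications, we may rearrange the prime factors and assume that $T$ is the sum of a simple triangulation $T_0$ and $s$ copies of $T_\st$. Define $T_0'$ and $s'$ in the same way. If there are no simple factors, $T_0$ is the triangulation with three vertices.

The preimage in $\La(T)$ of a gluing triangle is a separating circle. So $H_1$ splits orthogonally, and each summand is generated by the $\gamma_e$ of the edges on its side. Normalizing each gluing triangle as in Subsection \ref{ssec:sums} gives, up to translation,
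$$X(T)=X(T_0)\times X(T_\st)^s.$$
In $T_\st$, an edge at a vertex of degree two has equal apexes, so its cross-ratio is constant. The cross-ratios of the two parallel edges are not constant. Thus the classes with constant monodromy form a subgroup of rank one in $H_1(\La(T_\st);\Z)\cong\Z^2$. For $T_0$ there are no such non-zero classes, by Lemma \ref{lem:lattice}(a).

Let $A\subset H_1(\La(T);\Z)$ be the subgroup of classes with constant monodromy on $X(T)$. It has rank $s$, and $A^\perp=A\oplus H_1(\La(T_0);\Z)$. The monodromies along $A^\perp$, multiplied by constants, form the group $U(T_0)$, and the induced form on $A^\perp/A$ is that of $T_0$. Therefore (ii) gives $s=s'$ and an equivalence $T_0\to T_0'$.

By Corollary \ref{cor:factors}, the prime factors of $T_0$ and $T_0'$ are paired by equivalences. Paired factors have the same number of vertices. With four vertices both are tetrahedra, and with six both are octahedra. With more than six, Theorem \ref{thm:reconstruction} and Lemma \ref{lem:disk}(a) show that they become isomorphic after half-turns. A half-turn is its own inverse, so (iii) follows.

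The unoriented statement holds because $\La(\overline{T'})$ is isotopic to $\La(T')$ with the reversed orientation.
\end{proof}

Corollary \ref{cor:rigid} is the case of a single prime factor that admits no half-turn.

For the examples, let $P$ be the icosahedral triangulation of type $(2,1)$. It has $72$ vertices and is dual to a chiral fullerene. It is prime and has no belts \cite{Dos}, and $P\not\cong\overline P$. Its twelve vertices of degree five are pairwise non-adjacent, and all other vertices have degree six.

\begin{example}[Isotopic surfaces from different primes]
Delete from $P$ an edge $ac$ with $\deg a=5$ and $\deg c=6$. This leaves a disk bounded by a 4-cycle. Glue two copies of this disk, matching $a$ with $a$ and $c$ with $c$. The result is a prime triangulation with a vertex of degree eight. Its half-turn matches $a$ with $c$, and has no vertex of degree eight. The two triangulations are not isomorphic, even up to reflection, and yet their surfaces of genus $137$ are Legendrian isotopic.\hfill$\Box$
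\end{example}

\begin{example}[Non-isotopic surfaces with the same flag moduli]
By Corollary \ref{cor:rigid}, no Legendrian isotopy takes $\La(P)$ to itself reversing the orientation. By Theorem \ref{thm:main}, the surfaces $\La(P\#P)$ and $\La(P\#\overline P)$ are not isotopic, even as unoriented Legendrians. Both have flag moduli space $\mathcal M(P)\times\mathcal M(P)$, and the two triangulations have the same chromatic polynomial. Hence the intersection form cannot be dropped from condition (ii).\hfill$\Box$
\end{example}

\end{document}
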